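# Sharp global well-posedness of the periodic KP-II equation in $H^{-1/2,0}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-II equation on $\mathbb T^2$ is globally well-posed in $H^{s,0}$ for all $-\frac12\le s<0$ and for data of arbitrary size. This includes the scaling-critical space. We also prove norm inflation for every $s<-\frac12$, so the threshold is sharp. The best previous results were local well-posedness for $s>-\frac1{90}$ and ill-posedness for $s<-1$.

## 1. Introduction

We study the KP-II equation
$$\partial_tu+\partial_x^3u+\partial_x^{-1}\partial_y^2u=u\,\partial_xu,\qquad (x,y)\in\mathbb T^2,\quad \mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1.1}$$
Let $H^{s,0}$ be the space of real distributions with $\hat u(0,\eta)=0$ for all $\eta$ and
$$\|u\|_{H^{s,0}}^2=\sum_{\xi\ne0,\ \eta}|\xi|^{2s}|\hat u(\xi,\eta)|^2<\infty .$$
The scaling-critical exponent is $s=-\frac12$.

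### Previous results

Bourgain [1] proved that (1.1) is globally well-posed for real data with zero $x$-mean in $L^2(\mathbb T^2)$, and in $H^k(\mathbb T^2)$ for every $k\ge0$. In particular, smooth data $u_0$ have unique global smooth solutions, which we denote by $\Phi_tu_0$.

Herr, Schippa and Tzvetkov [10] proved local well-posedness in $H^{s,0}$ for $s>-\frac1{90}$. To our knowledge this is the best result to date; see also the recent accounts in [3, 19]. They also observe that the flow map is not $C^3$ for $s<-\frac14$.

More is known on other domains. Local well-posedness holds for $s>-\frac14$ on $\mathbb T\times\mathbb R$ [7]. On $\mathbb R^2$ it holds for $s\ge-\frac12$, and small data in $\dot H^{-1/2,0}$ have global solutions [8, 9].

In the other direction, Molinet's theorem for KdV [16] gives ill-posedness of (1.1) for $s<-1$. Carles [3] proved norm inflation in the same range, and pointed out the gap between $-1$ and the scaling exponent $-\frac12$.

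### New results

**Theorem 1.1.** *Let $-\frac12\le s<0$. For every $T>0$, the map $u_0\mapsto(\Phi_tu_0)_{|t|\le T}$ extends uniquely from smooth data to a continuous map*
$$H^{s,0}\to C([-T,T];H^{s,0}).$$
*The extended maps $\Phi_t$ form a group and agree with Bourgain's flow on $L^2$. If $\mathcal B\subset H^{s,0}$ is precompact, so is $\{\Phi_tu_0:t\in\mathbb R,\ u_0\in\mathcal B\}$. If $s>-\frac12$, then moreover*
$$\sup_{t\in\mathbb R}\|\Phi_tu_0\|_{H^{s,0}}\le C_s\|u_0\|_{H^{s,0}}\big(1+\|u_0\|_{H^{s,0}}\big)^{\frac{2|s|}{1+2s}}. \tag{1.2}$$

**Theorem 1.2.** *Let $s<-\frac12$. There are smooth data $u_n$ and times $t_n\to0^+$ such that $\|u_n\|_{H^{s,0}}\to0$ and $\|\Phi_{t_n}u_n\|_{H^{s,0}}\to\infty$.*

The notion of well-posedness in Theorem 1.1, unique continuous extension of the flow, is the one used in [10]. Some selection of solutions is necessary, since weak solutions in $C_tH^{s,0}$ are not unique for any $s<0$ [19].

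### Method

We use the method of commuting flows of Killip and Vişan [11]. Whether it extends to two-dimensional models is mentioned as open in [10]. There are two main steps.

1. We construct conserved quantities that control the $H^{s,0}$ norms (Section 3). We sum $m$ Floquet exponents of the heat operator $\partial_y-2\kappa\partial_x-\partial_x^2+u$ and integrate over $\kappa\in\mathbb R$. The quadratic part of the result is a multiple of $\sum|\hat u|^2/\max(m,|\xi|)$. These quantities play the role of the one-dimensional conservation laws in [12, 13].
2. We approximate KP-II by flows built from the product $\rho_\kappa$ of the positive eigenfunctions of this operator and of its transpose (Sections 4–7). The approximation converges when it is observed through the variable $\rho_0$.

Several ingredients are classical: the Lax pair [6], the Floquet theory of the heat operator [14], invariant Floquet bundles [4], and squared eigenfunction symmetries [15, 17]. Equation (4.4) below inverts the Miura map, which was studied in the critical space on $\mathbb R^2$ by Pompili [18]. The proof of Theorem 1.2 combines the generation of a mean flow, as in [3], with a small-dispersion and scaling argument in the spirit of [5].

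Apart from textbook facts, we use only Bourgain's theorem as stated above and, in Section 8, the smooth theory of periodic KdV.

## 2. Preliminaries

### 2.1. Notation

Put $\gamma=2\sqrt3\,\pi$ and $\mathbb M=\mathbb T\times(\mathbb R/\gamma\mathbb Z)$. The function $6u(t,x,\sqrt3y)$ solves (1.1) exactly when $u$ solves
$$u_t=V(u):=-u_{xxx}+6uu_x-3\partial_x^{-1}u_{yy}\quad\text{on }\mathbb M. \tag{2.1}$$
From now on $\Phi_t$ is the flow of (2.1). We write $\mathcal H^s$ for the space $H^{s,0}$ on $\mathbb M$, $\mathcal H=\mathcal H^{-1/2}$, and $\mathcal S$ for the smooth elements of $\mathcal H$.

Measures on $\mathbb M$ and its factors are normalized, and $\|\cdot\|_r$ is the $L^r$ norm. We write $\langle f\rangle$ for the mean over $\mathbb M$ and $\langle f,g\rangle=\langle fg\rangle$. The mean in $x$ alone is $\bar f(y)$, and $\Pi f=f-\bar f$. The operator $\partial_x^{-1}$ includes the projection $\Pi$. Translations are denoted by $\tau_z$, $z\in\mathbb R^2$, and $d$ is the derivative with respect to $u$.

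For $\kappa\in\mathbb R$ let $\partial^\kappa=\partial_y-2\kappa\partial_x$. Its symbol is $i\sigma$, where
$$\sigma=\eta-2\kappa\xi .$$
We will use the weight
$$w(a,\sigma)=a^{1/3}(a+|\sigma|)^{-4/3},\qquad w(a,\sigma)\le a^{-1},\qquad\int_{\mathbb R}w(a,\sigma)\,d\sigma=6 .$$

**Lemma 2.1.** *Let $a_\nu\ge1$ and $b_\nu\in\mathbb R$, with $\nu$ in a countable set. Let $\mathcal D$ act on $\gamma$-periodic sequence-valued functions by $(\mathcal DF)_\nu=(a_\nu\pm(\partial_y-ib_\nu))F_\nu$. For $2\le r,\tilde r\le\infty$,*
$$\|a^{1/r}\mathcal D^{-1}F\|_{L^r_y\ell^2}\lesssim\|a^{-1/\tilde r}F\|_{L^{\tilde r'}_y\ell^2}, \tag{2.2}$$
*and $\mathcal D^{-1}F\in C_y\ell^2$ when the right side is finite. For $2\le r\le6$,*
$$\|a^{1/r}\mathcal D^{-1}F\|^2_{L^r_y\ell^2}\lesssim\sum_{\nu,\eta}w_r(a_\nu,\eta-b_\nu)|\hat F_\nu(\eta)|^2, \tag{2.3}$$
*where*
$$w_r(a,\sigma)=\frac{a^{2/r}(1+|\sigma|)^{1-2/r}}{(a+1+|\sigma|)^2}\le w(a,\sigma).$$
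*The constants do not depend on $(a_\nu)$ or $(b_\nu)$.*

*Proof.* Solving the ODE gives
$$|(\mathcal D^{-1}F)_\nu(y)|\lesssim\int_0^\gamma e^{-a_\nu y'}|F_\nu(y\mp y')|\,dy'. \tag{2.4}$$
Young's inequality gives (2.2) for each component. Minkowski's inequality sums the components, because $\tilde r'\le2\le r$. Each component is continuous, and the case $r=\infty$ shows that their sup norms are square summable. This gives the continuity.

For (2.3), apply the embedding $H_y^{1/2-1/r}\subset L^r_y$ to each component, after shifting frequencies by the lattice point nearest to $b_\nu$. Then use Minkowski's inequality again. ∎

### 2.2. Isospectral paths

For $u\in\mathcal S$ and $\mu\in\mathbb R$ let
$$L_\mu=\partial^\mu-\partial_x^2+u=\partial_y+H_\mu(y),\qquad H_\mu=-\partial_x^2-2\mu\partial_x+u .$$
Note that $L_\mu=e^{-\mu x-\mu^2y}L_0\,e^{\mu x+\mu^2y}$. Let $U(y,y')$, $y\ge y'$, be the propagator of $L_\mu f=0$ on $L^2(\mathbb T)$. The monodromy operator $M_\mu=M_\mu[u]=U(\gamma,0)$ has a smooth kernel, which depends smoothly on any smooth parameters in $u$.

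Call $A=A(y)$ *admissible* if it is a $\gamma$-periodic family of real operators in $x$ that is smooth in $y$ with values in $\mathcal L(H^{k+3}(\mathbb T),H^k(\mathbb T))$ for every $k\in\mathbb Z$.

**Lemma 2.2.** *Let $u,h\in\mathcal S$. If $h=[A,L_\mu]$ with $A$ admissible, then $d(\operatorname{tr}M_\mu^k)\,h=0$ for all $k\ge1$.*

*Proof.* Since $h=[A,H_\mu]-A_y$, we have
$$\partial_y\big(U(\gamma,y)A(y)U(y,0)\big)=-U(\gamma,y)h(y)U(y,0).$$
By Duhamel's formula, the integral of the right side over $[0,\gamma]$ is $dM_\mu\,h$. Hence $dM_\mu\,h=[A(0),M_\mu]$. The claim follows by cyclicity of the trace, as $M_\mu$ is smoothing. ∎

A path $t\mapsto u(t)\in\mathcal S$ is *isospectral* if it is continuous in $\mathcal H$ and, for every $\mu$, the nonzero spectrum of $M_\mu[u(t)]$ is independent of $t$. The traces of the powers of $M_\mu$ determine $\det(1-zM_\mu)$. So a path is isospectral if these traces are constant along it.

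Write $u\sim v$ if an isospectral path joins $u$ to $v$. This is an equivalence relation. For $\mathcal B\subset\mathcal S$ put
$$\mathcal B^*=\{v\in\mathcal S:\ v\sim u\text{ for some }u\in\mathcal B\}.$$

The Lax pair identity, which can be checked by direct expansion, is
$$V(u)=[A_{\rm KP},L_0],\qquad A_{\rm KP}=-4\partial_x^3+6u\partial_x+3u_x+3(\partial_x^{-1}u_y). \tag{2.5}$$
Conjugating gives $V(u)=[e^{-\mu x}A_{\rm KP}e^{\mu x},L_\mu]$. Also $u_x=[\partial_x,L_\mu]$ and $u_y=[-H_\mu,L_\mu]$. By Lemma 2.2, $\mathcal B^*$ is therefore invariant under $\Phi_t$ and under translations.

## 3. Conserved quantities and compactness

Let $m\ge1$ be an odd integer. In this section, implicit constants do not depend on $m$ or $\kappa$. Define
$$\|u\|_{s,m}^2=\sum_{\xi,\eta}\max(m,|\xi|)^{2s}|\hat u(\xi,\eta)|^2,\qquad\|u\|_{(m)}=\|u\|_{-1/2,m}.$$
If $s<0$, then $\|u\|_{s,m}\to0$ as $m\to\infty$, uniformly on precompact subsets of $\mathcal H^s$.

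**Theorem 3.1.** *There is an absolute constant $\varepsilon_1>0$ such that the following holds for $-\frac12\le s<0$.*

*(a) If $u\sim v$ and $\|u\|_{(m)}\le\varepsilon_1$, then $\|v\|_{(m)}\le2\|u\|_{(m)}$ and $\|v\|_{s,m}\lesssim_s\|u\|_{s,m}$.*

*(b) If $\mathcal B\subset\mathcal S$ is precompact in $\mathcal H^s$, then so is $\mathcal B^*$.*

### 3.1. Setup

We identify operators on $L^2(\mathbb T)$ with matrices in the basis $e^{ijx}$, so that $\ell^2$ is the Hilbert–Schmidt norm. Let $P$ project onto the modes $|l|<m/2$, and let $Q=1-P$. Let $\alpha$ be the diagonal matrix with entries $\alpha_j=|j^2-m^2/4|$. For $|l|<m/2<|j|$ put
$$a_{jl}=j^2-l^2=\alpha_j+\alpha_l\ge1 .$$

Fix $\xi\ne0$. Exactly $\min(m,|\xi|)$ such pairs have $j-l=\xi$. For them $a_{jl}=|\xi|n$, where the numbers $n=|j+l|$ are distinct positive integers with
$$n>\big|m-|\xi|\big|. \tag{3.1}$$
Let $I_\xi$ be the set of these $n$. Define the quadratic forms
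$$E_\kappa(u)=\sum_{\xi,\eta}\sum_{n\in I_\xi}\frac{|\xi|n}{\xi^2n^2+\sigma^2}|\hat u(\xi,\eta)|^2,\qquad
\tilde E_\kappa(u)=\sum_{\xi,\eta}\sum_{n\in I_\xi}w(|\xi|n,\sigma)|\hat u(\xi,\eta)|^2 .$$
Since $|d\sigma|=2|\xi|\,d\kappa$ and $\min(m,|\xi|)/|\xi|=m/\max(m,|\xi|)$, we have
$$\int_{\mathbb R}E_\kappa(u)\,d\kappa=\frac{\pi m}2\|u\|_{(m)}^2,\qquad\int_{\mathbb R}\tilde E_\kappa(u)\,d\kappa=3m\|u\|^2_{(m)}. \tag{3.2}$$

We work with $\gamma$-periodic matrix functions $X(y)=QX(y)P$. The weight $a$ acts on them entrywise. Set
$$\|X\|_S=\|a^{1/3}X\|_{L^3_y\ell^2}+\|a^{1/6}X\|_{L^6_y\ell^2},$$
$$\|F\|_{S'}=\inf_{F=F_1+F_2}\Big(\|a^{-1/3}F_1\|_{L^{3/2}_y\ell^2}+\|a^{-1/6}F_2\|_{L^{6/5}_y\ell^2}\Big),$$
$$(\mathcal DX)_{jl}=\big(\partial_y+a_{jl}-2i\kappa(j-l)\big)X_{jl}.$$
By (2.2), $\mathcal D^{-1}$ is bounded from both $S'$ and $L^1_y\ell^2$ to $S\cap C_y\ell^2$. Let $\mathcal D^*$ be the adjoint for the inner product $(\cdot,\cdot)$ of $L^2_y\ell^2$.

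**Lemma 3.2.** *Let $Y$ be either $\mathcal D^{-1}(QuP)$ or $(\mathcal D^*)^{-1}(QuP)$. Then*
$$\|Y\|_S^2\lesssim\tilde E_\kappa(u),\qquad\|Y\|_S+\|Y\|_{L^\infty_y\ell^2}\lesssim\|u\|_{(m)}.$$

*Proof.* The first bound is (2.3). For the second, let $u_\xi(y)$ be the $\xi$-th Fourier coefficient of $u$ in $x$. By (2.3) and (2.4), it suffices to show for $r\in\{3,6\}$ that
$$\sum_{n\in I_\xi}w_r(|\xi|n,\sigma)\lesssim\frac1{\max(m,|\xi|)},\qquad
\sum_{n\in I_\xi}\Big(\int_0^\gamma e^{-|\xi|ny'}|u_\xi(y\mp y')|\,dy'\Big)^2\lesssim\frac{\|u_\xi\|_2^2}{\max(m,|\xi|)}.$$

Suppose $|\xi|\le m/2$. There are $|\xi|$ terms, and $a=|\xi|n\ge|\xi|m/2$ by (3.1). Use $w_r\le a^{-1}$ in the first sum and Cauchy–Schwarz in the second.

Suppose $|\xi|>m/2$. For a nonnegative decreasing function $f$ we have $\sum_{n\ge1}f(|\xi|n)\le|\xi|^{-1}\int_0^\infty f$. In the first sum take
$$f(a)=(1+|\sigma|)^{1-2/r}(a+1+|\sigma|)^{2/r-2}\ge w_r(a,\sigma),$$
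whose integral is $(1-2/r)^{-1}$. In the second sum, use the boundedness of the Laplace transform on $L^2(0,\infty)$. ∎

**Lemma 3.3.** *We have*
$$\|QuX\|_{S'}+\|XuP\|_{S'}\lesssim\|u\|_{(m)}\|X\|_S,\qquad\|XuX'\|_{L^1_y\ell^2}\lesssim\|u\|_{(m)}\|X\|_S\|X'\|_S .$$

*Proof.* Fix $y$ and put $\nu(y)^2=\sum_\xi|u_\xi(y)|^2/\max(m,|\xi|)$. Thus $\|\nu\|_{L^2_y}=\|u\|_{(m)}$. We claim that the matrix $(u_{j-k})$ can be split as $u'+u''$ with
$$\|\alpha^{-1/3}u'\alpha^{-1/6}\|_{\rm op}+\|\alpha^{-1/6}u''\alpha^{-1/3}\|_{\rm op}\lesssim\nu(y). \tag{3.3}$$

Let $u_{\rm lo}$ be the part of $u$ with $|\xi|\le2m$. Then $\|u_{\rm lo}\|_{L^2_x}\lesssim m^{1/2}\nu$. We have $\alpha_j\gtrsim m\big(1+\big||j|-\frac{m-1}2\big|\big)$. Split a function $g(x)$ into its modes $j\ge0$ and $j<0$, shift their frequencies by $\mp\frac{m-1}2$, and use $H^{1/3}\subset L^6$ and $H^{1/6}\subset L^3$. This gives
$$\|\alpha^{-1/3}g\|_{6}\lesssim m^{-1/3}\|g\|_{2},\qquad\|\alpha^{-1/6}g\|_{3}\lesssim m^{-1/6}\|g\|_{2}.$$
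By Hölder's inequality, $\|\alpha^{-1/3}u_{\rm lo}\alpha^{-1/6}\|_{\rm op}\lesssim\nu$. We put $u_{\rm lo}$ into $u'$.

The remaining entries have $\xi=j-k$ with $|\xi|>2m$. Put such an entry into $u'$ if $|j|\ge|k|$, and into $u''$ otherwise. In the first case $|j|\ge|\xi|/2>m$, so $\alpha_j\gtrsim\max(|\xi|,|k|)^2$. Also $\alpha_k\ge(|k|-m/2)^2$. Hence
$$\sum_{j-k=\xi,\ |j|\ge|k|}\alpha_j^{-2/3}\alpha_k^{-1/3}\lesssim|\xi|^{-4/3}\sum_{|k|\le|\xi|}\big||k|-\tfrac m2\big|^{-2/3}+\sum_{|k|>|\xi|}k^{-2}\lesssim|\xi|^{-1}.$$
So these entries satisfy (3.3), even in the Hilbert–Schmidt norm. The entries of $u''$ are treated symmetrically. This proves (3.3).

Since $a_{jl}\ge\max(\alpha_j,\alpha_l)$, (3.3) gives for each $y$
$$\|a^{-1/3}(Qu'X)\|_{\ell^2}+\|a^{-1/3}(Xu''P)\|_{\ell^2}\lesssim\nu\|a^{1/6}X\|_{\ell^2},$$
$$\|a^{-1/6}(Qu''X)\|_{\ell^2}+\|a^{-1/6}(Xu'P)\|_{\ell^2}\lesssim\nu\|a^{1/3}X\|_{\ell^2},$$
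$$\|XuX'\|_{\ell^2}\lesssim\nu\big(\|a^{1/3}X\|_{\ell^2}\|a^{1/6}X'\|_{\ell^2}+\|a^{1/6}X\|_{\ell^2}\|a^{1/3}X'\|_{\ell^2}\big).$$
Hölder's inequality in $y$ finishes the proof. ∎

### 3.2. The conservation law

**Proposition 3.4.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose $u$ and $v$ are joined by an isospectral path on which $\|\cdot\|_{(m)}\le\varepsilon\le\varepsilon_0$. Then for all $\kappa\in\mathbb R$,*
$$|E_\kappa(v)-E_\kappa(u)|\lesssim\varepsilon\big(\tilde E_\kappa(u)+\tilde E_\kappa(v)\big). \tag{3.4}$$

*Proof.* Let $u\in\mathcal S$ with $\|u\|_{(m)}\le\varepsilon$. Consider the Riccati equation
$$\mathcal DX=-QuP+\mathcal N(X),\qquad\mathcal N(X)=XuP-QuX+XuX. \tag{3.5}$$
Put $X_1=-\mathcal D^{-1}(QuP)$, so that $\|X_1\|_S\lesssim\varepsilon$ by Lemma 3.2. By Lemma 3.3, the map $X\mapsto X_1+\mathcal D^{-1}\mathcal N(X)$ is a contraction of the unit ball of $S$ if $\varepsilon_0$ is small. Its fixed point $X$ lies in $C_y\ell^2$ and satisfies $\|X\|_S\le2\|X_1\|_S$. It depends continuously in $S$ on $u$, for the topology of $\mathcal H$.

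Define
$$\mathcal E(u)=-\operatorname{Re}\frac1\gamma\int_0^\gamma\operatorname{tr}(PuX)\,dy=-\operatorname{Re}\,(X,QuP).$$
The second equality uses that $u$ is real. The contribution of $X_1$ is exactly $E_\kappa(u)$. With $Y=(\mathcal D^*)^{-1}(QuP)$ we thus have
$$\mathcal E(u)=E_\kappa(u)-\operatorname{Re}\,(\mathcal N(X),Y).$$
By Lemmas 3.2 and 3.3, $\mathcal E$ is continuous for the topology of $\mathcal H$, and
$$|\mathcal E(u)-E_\kappa(u)|\lesssim\varepsilon\|X\|_S\|Y\|_S+\varepsilon\|X\|_S^2\|Y\|_{L^\infty_y\ell^2}\lesssim\varepsilon\tilde E_\kappa(u).$$
It remains to show that $\mathcal E$ is constant along the path.

Let $B(y)$ be the $m\times m$ matrix solving $B'=-(PH_\kappa P+PuX)B$ on $\operatorname{ran}P$, with $B(0)=I$. Put $\Psi=(P+X)B$. Then $\Psi'=-H_\kappa\Psi$ entry by entry: the $P$-component of this equation is the definition of $B$, and the $Q$-component is (3.5). The columns of $\Psi$ lie in $C_yL^2_x$ and $u$ is bounded, so $\Psi(y)=U(y,0)\Psi(0)$ by uniqueness for the Duhamel equation. As $X$ is periodic,
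$$M_\kappa\,(P+X(0))=(P+X(0))\,B(\gamma).$$
The map $P+X(0)$ is injective on $\operatorname{ran}P$. So every eigenvalue of the invertible matrix $B(\gamma)$ is a nonzero eigenvalue of $M_\kappa$.

Since $\bar u=0$, we have $\operatorname{tr}(PuP)=0$. Liouville's formula then gives
$$\log|\det B(\gamma)|=\gamma\,\mathcal E(u)-\gamma\sum_{|l|<m/2}l^2 .$$
Thus $\mathcal E(u)$ lies in a countable set determined by the spectrum of the compact operator $M_\kappa$. Along an isospectral path, $\mathcal E$ is continuous and takes countably many values. Hence it is constant. ∎

### 3.3. Proof of Theorem 3.1

(a) Let $u(t)$ be an isospectral path starting at $u$. As long as $\|u(t)\|_{(m)}\le3\varepsilon_1\le\varepsilon_0$, we may integrate (3.4) in $\kappa$. By (3.2),
$$\big|\|u(t)\|_{(m)}^2-\|u\|_{(m)}^2\big|\lesssim\varepsilon_1\big(\|u(t)\|_{(m)}^2+\|u\|^2_{(m)}\big).$$
For small $\varepsilon_1$ this gives $\|u(t)\|_{(m)}\le2\|u\|_{(m)}$. By continuity the bound holds on the whole path.

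The hypothesis also holds with $m$ replaced by $3^km$, $k\ge0$. For $-\frac12<s<0$, summing two geometric series shows that
$$\sum_{k\ge0}(3^km)^{1+2s}\|u\|^2_{(3^km)}\approx_s\|u\|_{s,m}^2 .$$
This gives the second bound.

(b) First let $s=-\frac12$. Let $\varepsilon\le\varepsilon_1$ be a small absolute constant. Fix $m$ such that $\|u\|_{(m)}\le\varepsilon$ on $\mathcal B$. By (a), $\|v\|_{(m)}\le2\varepsilon$ on $\mathcal B^*$. So $\mathcal B^*$ is bounded, and we must show that
$$\Theta:=\lim_{R\to\infty}\ \sup_{v\in\mathcal B^*}\sum_{|(\xi,\eta)|>R}\frac{|\hat v(\xi,\eta)|^2}{\max(m,|\xi|)}$$
vanishes. Write
$$E^K(v):=\frac2{\pi m}\int_{|\kappa|>K}E_\kappa(v)\,d\kappa=\sum_{\xi,\eta}\omega_K(\xi,\eta)\frac{|\hat v(\xi,\eta)|^2}{\max(m,|\xi|)},$$
and define $\tilde E^K$ and $\tilde\omega_K$ from $\tilde E_\kappa$ in the same way. Then $0\le\omega_K\le1$ and $0\le\tilde\omega_K\le2$. Both tend to $0$ pointwise as $K\to\infty$.

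The number $1-\omega_K(\xi,\eta)$ is the average over $n\in I_\xi$ of
$$\frac2\pi\int_{-K}^K\frac{n\,d\kappa}{n^2+(\eta/\xi-2\kappa)^2}.$$
If $|(\xi,\eta)|\to\infty$, then $\min I_\xi+|\eta/\xi|\to\infty$ by (3.1). So for fixed $K$ we have $\omega_K\to1$ at infinity. These properties imply
$$\Theta\le\sup_{\mathcal B^*}E^K\ \text{ for all }K,\qquad\limsup_{K\to\infty}\sup_{\mathcal B^*}\tilde E^K\le2\Theta,\qquad\lim_{K\to\infty}\sup_{\mathcal B}(E^K+\tilde E^K)=0 .$$
Now integrate (3.4) over $|\kappa|>K$, take the supremum over $v\in\mathcal B^*$, and let $K\to\infty$. We get $\Theta\le C\varepsilon\Theta$ with an absolute constant $C$. Hence $\Theta=0$ if $\varepsilon$ is small.

Next let $s>-\frac12$. We know that $\mathcal B^*$ is precompact in $\mathcal H$. By (a), $\sup_{\mathcal B^*}\|v\|_{s,m}\to0$ as $m\to\infty$. Together these give precompactness in $\mathcal H^s$. ∎

## 4. Positive eigenfunctions

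Define the real Banach spaces
$$Z=\{\phi\in C_yH^{1/2}_x:\ \phi_x\in L^3(\mathbb M)\},\qquad W=\{f\in L^2(\mathbb M):\ f_x\in L^2(\mathbb M)\}.$$

**Lemma 4.1.** *For every $r<\infty$, the map $\phi\mapsto e^\phi$ is smooth from $Z$ to $C_yL^r_x\cap W$. It is bounded and Lipschitz on bounded sets.*

*Proof.* The Hausdorff–Young and Hölder inequalities give $\|f\|_{L^r(\mathbb T)}\le C\sqrt r\|f\|_{H^{1/2}}$ for $r\ge2$. So the $k$-fold product $Z^k\to C_yL^r_x$ has norm at most $(C\sqrt{kr})^k$. By the Leibniz rule and $L^3\cdot L^6\subset L^2$, its norm as a map into $W$ is at most $(C'\sqrt k)^k$. The exponential series therefore has infinite radius of convergence. ∎

Put
$$R_\kappa^\pm=(\pm\partial^\kappa-\partial_x^2)^{-1}\Pi,\qquad\beta_\kappa(u)^2=\sum_{\xi,\eta}w(\xi^2,\sigma)|\hat u(\xi,\eta)|^2,\qquad\operatorname{Av}_KF_\kappa=\frac1K\int_K^{2K}F_\kappa\,d\kappa .$$

**Lemma 4.2.** *Uniformly in $\kappa$, the operators $R=R^\pm_\kappa$ satisfy*
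$$\|Ru\|_Z\lesssim\|u\|_{\mathcal H},\qquad\|RF\|_Z\lesssim\|F\|_{3/2},\qquad\|RF\|_2\lesssim\|F\|_1, \tag{4.1}$$
$$\|\partial_xRu\|_2+\|Ru\|_6\lesssim\beta_\kappa(u),\qquad\|\partial_xRF\|_2+\|RF\|_6\lesssim\|F\|_{6/5}. \tag{4.2}$$
*As $\kappa,K\to\infty$, uniformly for $u$ in compact subsets of $\mathcal H$,*
$$\|R^\pm_\kappa u\|_Z\to0,\qquad\operatorname{Av}_K\kappa\beta_\kappa(u)^2\to0,\qquad\big\|\operatorname{Av}_K\kappa(R^+_\kappa+R^-_\kappa)u\big\|_2\to0. \tag{4.3}$$

*Proof.* Apply (2.2) with $a_\xi=\xi^2$ to $|\xi|^{1/2}F$. This shows that $R$ maps both $L^2_yH^{-1/2}_x$ and $L_y^{3/2}H_x^{-1/6}$ into $C_yH_x^{1/2}\cap L^3_yH_x^{7/6}$. The embedding $H^{1/6}\subset L^3$ and its dual give the first two bounds in (4.1). The third follows from $\sum_{\xi\ne0,\eta}(\xi^4+\sigma^2)^{-1}\lesssim\sum_{\xi\neq0}\xi^{-2}$.

For (4.2), use (2.3) and (2.2) with $r\in\{2,6\}$ and $\tilde r=6$, together with $H^{1/3}\subset L^6$ and its dual.

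The limits (4.3) are clear for trigonometric polynomials. By density, it suffices to have bounds in terms of $\|u\|_{\mathcal H}$ that are uniform in $\kappa$ and $K$. For the first limit this is (4.1). For the second, $\int\beta_\kappa^2\,d\kappa=3\|u\|_{\mathcal H}^2$. For the third, $R_\kappa^++R_\kappa^-$ has the positive symbol $2\xi^2/(\xi^4+\sigma^2)$, whose integral in $\kappa$ is $\pi/|\xi|$. ∎

Fix a small absolute constant $\varepsilon_2>0$ and let
$$\mathcal O=\Big\{u\in\mathcal H:\ \sup_{\kappa\ge0,\,\pm}\|R_\kappa^\pm u\|_Z<\varepsilon_2\Big\}.$$
This set is open and translation invariant. For $u\in\mathcal O$ and $\kappa\ge0$, (4.1) and the contraction principle give unique small solutions $\phi^\pm\in Z$ of
$$\phi^\pm=R_\kappa^\pm\big((\phi_x^\pm)^2-u\big). \tag{4.4}$$
They satisfy
$$\|\phi^\pm\|_Z\le2\|R_\kappa^\pm u\|_Z,\qquad\|\phi_x^\pm\|_2+\|\phi^\pm\|_6\lesssim\beta_\kappa(u). \tag{4.5}$$
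The second bound follows from (4.2) after absorbing the term $\|\phi_x^2\|_{6/5}\le\|\phi_x\|_2\|\phi_x\|_3$.

The identity $R^\pm_\kappa-R^\pm_{\kappa'}=\pm2(\kappa-\kappa')R^\pm_\kappa\partial_xR^\pm_{\kappa'}$ shows that $R_\kappa^\pm:\mathcal H+L^{3/2}\to Z$ is smooth in $\kappa$. By the implicit function theorem, $\phi^\pm\in Z$ is a smooth function of $(\kappa,u)$.

Let $\lambda=\langle(\phi_x^+)^2\rangle$. Let $\zeta(y)$ be the mean-zero primitive of $\overline{(\phi_x^+)^2}-\lambda$, and let $\theta=\phi^++\phi^-$. Define
$$p_\kappa=e^{\phi^++\zeta},\qquad\rho_\kappa=e^\theta\big/\,\overline{e^\theta},\qquad q_\kappa=\rho_\kappa/p_\kappa,\qquad J_\kappa=\rho_\kappa(\phi^+-\phi^-)_x .$$
We drop the subscript when no confusion can arise. Note that $\bar\rho=1$, and that $\overline{e^\theta}\ge1$ by Jensen's inequality. By Lemma 4.1, $\log p$ and $\log q$ are smooth $Z$-valued functions of $(\kappa,u)$, with
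$$\|\log p\|_Z+\|\log q\|_Z\lesssim\|\phi^+\|_Z+\|\phi^-\|_Z. \tag{4.6}$$
Hence $p,q,\rho\in C_yL^r_x\cap W$ and $J\in L^2$ are smooth and uniformly bounded functions of $(\kappa,u)$. All these maps commute with translations.

**Regularity principle.** Let $\mathcal F(t,u)$ be a smooth map from a translation-invariant open subset of $\mathbb R^n\times\mathcal H$ into $\mathcal H$ or $L^2$, and suppose it commutes with translations. If $u(t)$ is smooth in $(t,x,y)$, then so is $\mathcal F(t,u(t))$. Indeed, $\tau_z\mathcal F(t,u(t))=\mathcal F(t,\tau_zu(t))$ is smooth in $(t,z)$. So all derivatives of $\mathcal F(t,u(t))$ in $(t,x,y)$ are continuous in $t$ with values in the target space.

In particular, for $u\in\mathcal O\cap\mathcal S$, all the functions above are smooth in $(\kappa,x,y)$. In that case
$$(L_\kappa+\lambda)p=0,\qquad(L_\kappa^T+\lambda)q=0,\qquad J=p_xq-pq_x,\qquad\partial^\kappa\rho=J_x, \tag{4.7}$$
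where $L_\kappa^T=-\partial^\kappa-\partial_x^2+u$.

The first equation is (4.4) for $\phi^+$. In the same way, (4.4) for $\phi^-$ gives a periodic function $\tilde q=e^{\phi^-+\tilde\zeta(y)}$ and a constant $\tilde\lambda$ with $(L_\kappa^T+\tilde\lambda)\tilde q=0$. Then $\partial_y\overline{p\tilde q}=(\tilde\lambda-\lambda)\overline{p\tilde q}$. Since $\overline{p\tilde q}$ is positive and periodic, it is constant and $\tilde\lambda=\lambda$. As $q=\tilde q/\overline{p\tilde q}$, the second equation follows. The last two follow by direct computation.

**Lemma 4.3.** *The map $u\mapsto\rho_0[u]$ is injective on $\mathcal O$.*

*Proof.* By density, $\partial_y\rho_0=\partial_xJ_0$ for all $u\in\mathcal O$. Suppose two potentials have the same $\rho_0$. Then their functions $J_0$ differ by some $c(y)$. For both potentials $J_0/\rho_0$ has zero $x$-mean, so $c\cdot\overline{1/\rho_0}=0$ and $c=0$.

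Thus the two potentials have the same $\phi^+-\phi^-=\partial_x^{-1}(J_0/\rho_0)$ and the same $\phi^++\phi^-=\Pi\log\rho_0$. By (4.4) they have the same image under $R_0^+$, so they coincide. ∎

## 5. Algebraic identities

In this section $u\in\mathcal O\cap\mathcal S$.

**Lemma 5.1.** *Let $\kappa\ge0$ and $h\in\mathcal S$. If $h=[A,L_\kappa]$ with $A$ admissible, then*
$$d\rho_\kappa\,h=q\,Ap-p\,A^Tq .$$

*Proof.* First, the kernel of $L_\kappa+\lambda$ on $C^\infty(\mathbb M)$ is spanned by $p$. Indeed, if $pf$ is in the kernel, then $\partial^\kappa f=f_{xx}+2(p_x/p)f_x$. Multiply by $\rho f$, integrate, and use (4.7). This gives $\langle\rho f_x^2\rangle=0$. So $f_x=0$, and then $f_y=0$. Likewise the kernel of $L_\kappa^T+\lambda$ is spanned by $q$.

Let a dot denote the derivative in the direction $h$. We have $hp=-(L_\kappa+\lambda)Ap$. Differentiating $(L_\kappa+\lambda)p=0$ therefore gives
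$$(L_\kappa+\lambda)(\dot p-Ap)=-\dot\lambda p.$$
Pairing with $q$ shows that $\dot\lambda=0$. Hence $\dot p=Ap+cp$ for some constant $c$.

Transposing gives $h=[-A^T,L_\kappa^T]$, so in the same way $\dot q=-A^Tq+c'q$. Finally, $\langle\rho\rangle=1$ forces $c+c'=0$. ∎

For $\kappa>0$ define
$$f=p_\kappa q_0,\qquad g=q_\kappa p_0,\qquad\mathsf a=\kappa(\kappa+\partial_x)^{-1}f,\qquad\mathsf b=\kappa(\kappa-\partial_x)^{-1}g .$$

**Proposition 5.2.** *For $\kappa>0$ and real $\mu\ne\kappa$,*
$$d\rho_0\,V(u)=-4\partial_x\big(\rho_{0,xx}-3p_{0,x}q_{0,x}-\tfrac32u\rho_0\big), \tag{5.1}$$
$$\partial_x\big(d\rho_\kappa\,V(u)\big)=dV(u)\,\partial_x\rho_\kappa, \tag{5.2}$$
$$2\partial_x\rho_\kappa=\big[p_\kappa(\partial_x+\mu-\kappa)^{-1}q_\kappa,\ L_\mu\big], \tag{5.3}$$
$$d\rho_0\,(\partial_x\rho_\kappa)=-\frac1{2\kappa^2}\partial_x(\mathsf{ab}), \tag{5.4}$$
$$\kappa^2\mathsf{ab}=\kappa^2\rho_\kappa\rho_0-\kappa(\rho_0J_\kappa-\rho_\kappa J_0)+(\mathsf{ab})_{xx}-3\mathsf a_x\mathsf b_x+\kappa^{-1}(\mathsf a_x\mathsf b_{xx}-\mathsf a_{xx}\mathsf b_x). \tag{5.5}$$

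*Proof.* For $\kappa\ge0$ put $\psi=e^{\kappa x+(\kappa^2+\lambda)y}p$ and $\psi^*=e^{-\kappa x-(\kappa^2+\lambda)y}q$. Then $L_0\psi=0$, $L_0^T\psi^*=0$ and $\psi\psi^*=\rho$.

*Proof of (5.1) and (5.2).* By (2.5) and Lemma 5.1,
$$d\rho_\kappa V(u)=\psi^*A_{\rm KP}\psi-\psi A_{\rm KP}^T\psi^*=\partial_x\big(-4\rho_{xx}+12\psi_x\psi_x^*+6u\rho\big).$$
For $\kappa=0$ this is (5.1).

Put $\mathcal J=\psi_x\psi^*-\psi\psi^*_x$. The equations for $\psi$ and $\psi^*$ give
$$\rho_y=\mathcal J_x,\qquad\mathcal J_y=\rho_{xxx}-4(\psi_x\psi_x^*)_x-2u_x\rho .$$
Hence $d\rho_\kappa V(u)=-\rho_{xxx}+6u\rho_x-3\mathcal J_y$. Its $x$-derivative is $-\rho_{xxxx}+6(u\rho_x)_x-3\rho_{yy}$. This equals $dV(u)\rho_x$, because $\bar\rho=1$.

*Proof of (5.3).* Let $F$ be smooth with $F(x+2\pi,y)=e^{2\pi\mu}F(x,y)$. Then $\psi^*F$ has multiplier $e^{2\pi(\mu-\kappa)}\ne1$ in $x$. On functions with this multiplier, $\partial_x$ has an inverse $\mathcal I$, which commutes with $\partial_y$. Put $\Omega=\mathcal I(\psi^*F)$. From
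$$\partial_y(\psi^*F)=\psi^*L_0F+\partial_x(\psi^*F_x-\psi^*_xF)$$
we get $\Omega_y=\mathcal I(\psi^*L_0F)+\psi^*F_x-\psi_x^*F$. Therefore
$$L_0(\psi\Omega)=\psi\Omega_y-2\psi_x\Omega_x-\psi\Omega_{xx}=\psi\,\mathcal I(\psi^*L_0F)-2\rho_xF .$$
That is, $[\psi\mathcal I\psi^*,L_0]=2\rho_x$. Conjugating by $e^{\mu x+\mu^2y}$ gives (5.3).

*Proof of (5.4).* We have $f=\mathsf a+\mathsf a_x/\kappa$ and $g=\mathsf b-\mathsf b_x/\kappa$. Apply Lemma 5.1 at the parameter $0$, using (5.3) with $\mu=0$. This gives
$$d\rho_0(2\partial_x\rho_\kappa)=\kappa^{-1}(g\mathsf a-f\mathsf b)=-\kappa^{-2}(\mathsf{ab})_x .$$

*Proof of (5.5).* We have $fg=\rho_\kappa\rho_0$ and $f_xg-fg_x=\rho_0J_\kappa-\rho_\kappa J_0$. On the other hand,
$$fg=\mathsf{ab}+\kappa^{-1}(\mathsf a_x\mathsf b-\mathsf a\mathsf b_x)-\kappa^{-2}\mathsf a_x\mathsf b_x,$$
$$f_xg-fg_x=\mathsf a_x\mathsf b-\mathsf a\mathsf b_x+\kappa^{-1}\big((\mathsf{ab})_{xx}-4\mathsf a_x\mathsf b_x\big)+\kappa^{-2}(\mathsf a_x\mathsf b_{xx}-\mathsf a_{xx}\mathsf b_x).$$
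Eliminating $\mathsf a_x\mathsf b-\mathsf a\mathsf b_x$ gives (5.5). ∎

## 6. The approximating vector fields

For $K\ge1$ define
$$G_K(u)=\operatorname{Av}_K8\kappa^4\partial_x\rho_\kappa[u],\qquad V_K(u)=G_K(u)+(\operatorname{Av}_K4\kappa^2)\,u_x+(\operatorname{Av}_K4\kappa)\,u_y .$$
Since $\rho_\kappa\in W$, the map $G_K:\mathcal O\to\mathcal H$ is smooth.

**Proposition 6.1.** *Let $\mathcal K\subset\mathcal O$ be compact and let $\varphi\in C^\infty(\mathbb M)$. Then*
$$\lim_{K\to\infty}\ \sup_{u\in\mathcal K\cap\mathcal S}\big|\big\langle d\rho_0\,(V_K(u)-V(u)),\varphi\big\rangle\big|=0 .$$

*Proof.* All limits below are uniform in $u\in\mathcal K\cap\mathcal S$.

By translation invariance and (4.7), $d\rho_0\,u_x=\partial_x\rho_0$ and $d\rho_0\,u_y=\partial_xJ_0$. So (5.4) gives
$$d\rho_0V_K(u)=-4\partial_x\operatorname{Av}_K\big(\kappa^2\mathsf{ab}-\kappa^2\rho_0-\kappa J_0\big).$$
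By (5.5), the expression in parentheses equals $T_1+T_2+T_3+T_4$, where
$$T_1=\kappa(\rho_\kappa-1)J_0,\qquad T_2=-\kappa J_\kappa\rho_0,\qquad T_3=\kappa^2(\rho_\kappa-1)\rho_0,$$
$$T_4=(\mathsf{ab})_{xx}-3\mathsf a_x\mathsf b_x+\kappa^{-1}(\mathsf a_x\mathsf b_{xx}-\mathsf a_{xx}\mathsf b_x).$$
By (5.1), it suffices to show that their averages converge as distributions to
$$0,\qquad-u\rho_0,\qquad-\tfrac12u\rho_0,\qquad\rho_{0,xx}-3p_{0,x}q_{0,x},$$
respectively. Below, $\phi^\pm$ and $\theta$ refer to the parameter $\kappa$.

*The term $T_1$.* By Lemma 4.1, $\|e^{|\theta|}\|_{12}\lesssim1$. Using $\overline{e^\theta}\ge1$ and (4.5), we get
$$\|\rho_\kappa-1\|_4\le2\|e^\theta-1\|_4\lesssim\|\theta\|_6\lesssim\beta_\kappa . \tag{6.1}$$
Let $e_2=e^\theta-1-\theta$. Then $0\le e_2\le\theta^2e^{|\theta|}$, so $\|e_2\|_{12/5}\lesssim\beta_\kappa^2$. Since $\bar\theta=0$,
$$\rho_\kappa-1-\theta=\frac{e_2-(1+\theta)\overline{e_2}}{1+\overline{e_2}} .$$
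Hence $\|\rho_\kappa-1-\theta\|_2\lesssim\beta_\kappa^2$. Next, (4.4), (4.5) and the last bound in (4.1) give $\|\theta+(R_\kappa^++R_\kappa^-)u\|_2\lesssim\beta_\kappa^2$. By (4.3),
$$\|\operatorname{Av}_K\kappa(\rho_\kappa-1)\|_2\to0. \tag{6.2}$$
As $J_0$ is bounded in $L^2$, we conclude that $\operatorname{Av}_KT_1\to0$ in $L^1$.

*The term $T_2$.* Let $D=\partial_x^{-1}\partial_y$, which is a symmetric operator. Put
$$\|F\|_*=\|F\|_4+\|F_x\|_2+\|DF\|_2 .$$
For a fixed test function $\varphi$, the norm $\|\rho_0\varphi\|_*$ is bounded uniformly in $u$. This follows from the bounds on $\rho_0$ and $J_0$ and the identity
$$\partial_y(\rho_0\varphi)=\partial_x(J_0\varphi)-J_0\varphi_x+\rho_0\varphi_y .$$
So it suffices to prove that, for smooth $F$,
$$|\langle\operatorname{Av}_K\kappa J_\kappa-u,F\rangle|\le o(1)\|F\|_* . \tag{6.3}$$

Put $\delta=\phi^+-\phi^-$, so that $J_\kappa=\delta_x+(\rho_\kappa-1)\delta_x$. By (4.5) and (6.1), $\|(\rho_\kappa-1)\delta_x\|_{4/3}\lesssim\beta_\kappa^2$. By (4.3), this part contributes $o(1)\|F\|_4$.

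Adding the two equations $(\pm\partial^\kappa-\partial_x^2)\phi^\pm=\Pi(\phi_x^\pm)^2-u$ gives
$$2(\kappa\delta_x-u)=D\delta_x-\theta_{xx}-\Pi\big((\phi_x^+)^2+(\phi_x^-)^2\big).$$
The pairing of the right side with $F$ is at most
$$\|\delta_x\|_2\|DF\|_2+\|\theta_x\|_2\|F_x\|_2+2\big(\|\phi_x^+\|_3^2+\|\phi^-_x\|_3^2\big)\|F\|_3 .$$
This is $o(1)\|F\|_*$, because $\|\phi^\pm\|_Z\to0$ by (4.3) and (4.5). This proves (6.3).

*The term $T_3$.* The last identity in (4.7) gives $2\kappa(\rho_\kappa-1)=D(\rho_\kappa-1)-\Pi J_\kappa$. Take $F=\rho_0\varphi$ and note that $\|\Pi F\|_*\le2\|F\|_*$. By (6.2) and (6.3),
$$\langle\operatorname{Av}_KT_3,\varphi\rangle=\tfrac12\langle\operatorname{Av}_K\kappa(\rho_\kappa-1),DF\rangle-\tfrac12\langle\operatorname{Av}_K\kappa J_\kappa,\Pi F\rangle=-\tfrac12\langle u,F\rangle+o(1).$$

*The term $T_4$.* By (4.3), (4.5) and (4.6), $\log p_\kappa$ and $\log q_\kappa$ tend to $0$ in $Z$. By Lemma 4.1, $f\to q_0$ and $g\to p_0$ in $W$.

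The operators $\kappa(\kappa\pm\partial_x)^{-1}$ have norm at most $1$ on $W$ and converge strongly to the identity. The functions $p_0[u]$ and $q_0[u]$, $u\in\mathcal K$, form a compact subset of $W$. Hence $\mathsf a\to q_0$ and $\mathsf b\to p_0$ in $W$.

It follows that $\mathsf{ab}\to\rho_0$ and $\mathsf a_x\mathsf b_x\to p_{0,x}q_{0,x}$ in $L^1$. Also $\mathsf a_{xx}/\kappa=f_x-\mathsf a_x$ and $\mathsf b_{xx}/\kappa=\mathsf b_x-g_x$ tend to $0$ in $L^2$. This gives the required limit. ∎

## 7. Proof of Theorem 1.1

**Proposition 7.1.** *Let $\mathcal B\subset\mathcal S$ be precompact in $\mathcal H$, and let $T>0$. Then $u\mapsto(\Phi_tu)_{|t|\le T}$ is uniformly continuous from $(\mathcal B,\|\cdot\|_{\mathcal H})$ to $C([-T,T];\mathcal H)$.*

*Proof.* By Theorem 3.1, the closure $\mathcal K$ of $\mathcal B^*$ in $\mathcal H$ is compact.

*Step 1: we may assume that $\mathcal K\subset\mathcal O$.* For $\mu\in\frac\pi\gamma\mathbb N$, the shear $\Gamma u(x,y)=u(x-2\mu y,y)$ is well defined on $\mathbb M$. It is an isometry of $\mathcal H$ and of $Z$, and $\partial^\kappa\Gamma=\Gamma\partial^{\kappa+\mu}$. Consequently
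$$M_\kappa[\Gamma u]=M_{\kappa+\mu}[u],\qquad R^\pm_\kappa\Gamma=\Gamma R^\pm_{\kappa+\mu},\qquad V(\Gamma u)=\Gamma\big(V(u)+12\mu u_y-12\mu^2u_x\big).$$
The first identity gives $(\Gamma\mathcal B)^*=\Gamma(\mathcal B^*)$. The second, with (4.3), gives $\Gamma\mathcal K\subset\mathcal O$ for large $\mu$. By the third, $\Phi_t\Gamma u$ and $\Gamma\Phi_tu$ differ by a translation that does not depend on $u$. So we may replace $\mathcal B$ by $\Gamma\mathcal B$.

*Step 2: the approximating flows.* Let $\Psi_t^K$ be the local flow of the smooth vector field $G_K$ on $\mathcal O$. It is smooth in $(t,u)$ and commutes with translations. By the regularity principle, the trajectory of any $u\in\mathcal B^*$ is smooth in $(t,x,y)$.

By (5.3) and Lemma 2.2, $d(\operatorname{tr}M_\mu^k)\,\partial_x\rho_\kappa=0$ for all $\kappa\ne\mu$. Averaging in $\kappa$ gives $d(\operatorname{tr}M^k_\mu)\,G_K=0$ for every $\mu$. So the trajectory is isospectral and stays in $\mathcal B^*$. As $\mathcal K$ is a compact subset of $\mathcal O$, the trajectory is global.

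Put $c_K=(\operatorname{Av}_K4\kappa^2,\operatorname{Av}_K4\kappa)$ and $\Phi_t^K=\tau_{tc_K}\Psi^K_t$, where $\tau_zu=u(\cdot+z)$. This is the flow of $V_K$ on $\mathcal B^*$. The locally Lipschitz map $G_K$ is Lipschitz on the compact set $\mathcal K$. By Gronwall's inequality,
$$\|\Phi_t^Ku-\Phi^K_tv\|_{\mathcal H}\le e^{C_K|t|}\|u-v\|_{\mathcal H},\qquad u,v\in\mathcal B^*. \tag{7.1}$$

*Step 3: commutation.* By (5.2), $dG_K\,V=dV\,G_K$ on $\mathcal O\cap\mathcal S$. So for $u\in\mathcal B^*$, the function $h(t)=V(\Psi^K_tu)$ solves the linear ODE $h'=dG_K(\Psi^K_tu)h$ in $\mathcal H$. By uniqueness, $V(\Psi^K_tu)=d\Psi^K_t(u)V(u)$. The same identity holds for $\Phi_t^K$, since $V$ commutes with translations.

Fix $u\in\mathcal B$ and $|t|\le T$. The curve $z(t')=\Phi^K_{t-t'}\Phi_{t'}u$ is smooth and lies in $\mathcal B^*$. By the identity just proved,
$$z'=V(z)-V_K(z),\qquad z(0)=\Phi^K_tu,\qquad z(t)=\Phi_tu .$$
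Integrate $\frac d{dt'}\langle\rho_0[z],\varphi\rangle$ and apply Proposition 6.1. For every test function $\varphi$,
$$\lim_{K\to\infty}\ \sup_{u\in\mathcal B,\ |t|\le T}\big|\langle\rho_0[\Phi_tu]-\rho_0[\Phi_t^Ku],\varphi\rangle\big|=0. \tag{7.2}$$

*Step 4: convergence in norm.* We claim that
$$\lim_{K\to\infty}\ \sup_{u\in\mathcal B,\ |t|\le T}\|\Phi_tu-\Phi^K_tu\|_{\mathcal H}=0. \tag{7.3}$$
Suppose not. By compactness of $\mathcal K$, there are $K_n\to\infty$, $u_n\in\mathcal B$ and $|t_n|\le T$ such that $\Phi_{t_n}u_n\to v$ and $\Phi^{K_n}_{t_n}u_n\to v'$, with $v\ne v'$ in $\mathcal K$. By (7.2) and the continuity of $\rho_0$, we get $\rho_0[v]=\rho_0[v']$. This contradicts Lemma 4.3.

By (7.1) and (7.3), the solution map on $\mathcal B$ is a uniform limit of Lipschitz maps. ∎

*Proof of Theorem 1.1.* Let $-\frac12\le s<0$, and let $u_n\in\mathcal S$ be a Cauchy sequence in $\mathcal H^s$. Put $\mathcal B=\{u_n\}$. By Proposition 7.1, the solutions $\Phi_tu_n$ form a Cauchy sequence in $C([-T,T];\mathcal H)$.

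By Theorem 3.1(b), these solutions take values in a compact subset of $\mathcal H^s$. On that set the $\mathcal H$ and $\mathcal H^s$ metrics are uniformly equivalent. So the solutions are Cauchy in $C([-T,T];\mathcal H^s)$.

A map from a dense subset into a complete metric space that preserves Cauchy sequences has a unique continuous extension. This defines the flow on $\mathcal H^s$. The group law and the agreement with the $L^2$ flow follow by density.

Let $\mathcal B\subset\mathcal H^s$ be precompact. The set $\mathcal B_1\subset\mathcal S$ of all Fourier truncations of its elements to balls $|(\xi,\eta)|\le R$ is also precompact. The orbits of $\mathcal B$ lie in the closure of $\mathcal B_1^*$, which is compact by Theorem 3.1(b).

Finally let $s>-\frac12$ and $u\in\mathcal S$. We have $\|u\|_{(m)}\le m^{-s-1/2}\|u\|_{\mathcal H^s}$. So Theorem 3.1(a) applies for some odd $m\lesssim_s(1+\|u\|_{\mathcal H^s})^{2/(1+2s)}$. It gives
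$$\|\Phi_tu\|_{\mathcal H^s}\le m^{|s|}\|\Phi_tu\|_{s,m}\lesssim_sm^{|s|}\|u\|_{\mathcal H^s}.$$
This is (1.2) for smooth data, and the general case follows by density. ∎

## 8. Proof of Theorem 1.2

We consider the KdV equation
$$U_t+U_{xxx}=6UU_x$$
on $\mathbb R/2\pi\Lambda\mathbb Z$, where $\Lambda\ge1$. Norms on this circle are taken with Lebesgue measure, so the Sobolev inequalities below are uniform in $\Lambda$. Smooth mean-zero data have global smooth solutions, which depend smoothly on the data [2]. These solutions conserve
$$\int U^2,\qquad\int\big(\tfrac12U_x^2+U^3\big),\qquad\int\big(\tfrac12U_{xx}^2+5UU_x^2+\tfrac52U^4\big).$$

Fix a nonzero even real function $\chi\in C_c^\infty(-1,1)$. Fix an odd real function $\varphi\in C_c^\infty(-2,2)$ with $\varphi(x)=x$ on $[-1,1]$. We use the data
$$U(0)=\frac AN\,\partial_x(\chi\sin Nx). \tag{8.1}$$

**Lemma 8.1.** *There are constants $c,c_1,C_0>0$, independent of $\Lambda$, with the following property. If $C_0\le A\le N^{3/2}$, then at time $t_N=c_1N^{-2}$,*
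$$\Big|\int U(t_N)\varphi\,dx\Big|\ge cA^2N^{-2}.$$

*Proof.* We have $\|U\|_2\lesssim A$. Since $A\le N^{3/2}$,
$$\|U\|_3^3\lesssim\|U\|_2^{5/2}\|U\|_{H^1}^{1/2}\lesssim(AN)^{3/2}\|U\|_{H^1}^{1/2}.$$
Conservation of energy then gives $\|U\|_{H^1}^2+\|U\|_3^3\lesssim A^2N^2$ for all times. Hence
$$\frac d{dt}\int U^2\varphi'=\int\big(U^2\varphi''''-3U_x^2\varphi''-4U^3\varphi''\big)=O(A^2N^2).$$
If $C_0$ is large, so is $N$, and then $\int U(0)^2\varphi'=\|U(0)\|_2^2\ge c_0A^2$ for some $c_0>0$. Also $\int U(0)\varphi=0$, because $\chi\sin Nx$ is odd. Integrating the identity $\frac d{dt}\int U\varphi=\int U\varphi'''-3\int U^2\varphi'$ gives
$$-\int U(t)\varphi\ge3c_0A^2t-CA^2N^2t^2-CAt .$$
Choose $c_1$ small, and then $C_0$ large. ∎

**The case $s<-1$.** This case is known [3]; we include it for completeness. Take $\Lambda=1$ and $A=N^{1+\epsilon}$, where $0<\epsilon<\min(\frac12,-1-s)$. Then $U$ is a $y$-independent solution of (2.1). As $N\to\infty$, we have $\|U(0)\|_{\mathcal H^s}\lesssim AN^s\to0$. By Lemma 8.1, $\|U(t_N)\|_{\mathcal H^s}\gtrsim N^{2\epsilon}\to\infty$.

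**The case $-1\le s<-\frac12$.** Fix $0<\epsilon<-\frac12-s$. Fix $b\in C_c^\infty(-2,2)$ with $0\le b\le1$ and $b=1$ on $[-1,1]$. For large $N$, let $U(t,x,Y)$ solve KdV with the data (8.1) and $A=N^{3/2}b(Y)$. It has zero $x$-mean and vanishes for $Y\notin\operatorname{supp}b$. Below, $C_N$ denotes constants that depend on $N$ but not on $\Lambda$ or $Y$.

The conservation laws give $\|U\|_{H^2}\le C_N$. Differentiating the equation in $Y$ gives
$$(\partial_t+\partial_x^3)U_Y=6(UU_Y)_x,\qquad(\partial_t+\partial_x^3)U_{YY}=6(UU_{YY}+U_Y^2)_x .$$
Integration by parts yields
$$\tfrac d{dt}\|U_Y\|_{H^1}\lesssim\|U\|_{H^2}\|U_Y\|_{H^1},$$
$$\big|\tfrac d{dt}\|U_{YY}\|_2\big|+\big|\tfrac d{dt}\|\partial_x^{-1}U_{YY}\|_2\big|\lesssim\|U\|_{H^2}\|U_{YY}\|_2+\|U_Y\|^2_{H^1}.$$
Initially $\partial_x^{-1}U_{YY}=N^{1/2}b''(Y)\chi\sin Nx$. By Gronwall's inequality,
$$\|U_x\|_{L^\infty_x}+\|\partial_x^{-1}U_{YY}\|_{L^2_x}\le C_N,\qquad0\le t\le t_N. \tag{8.2}$$

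Define $h>0$ by
$$\Lambda^{3/2+s}h^{1/2}=N^{\epsilon-1}.$$
For fixed $N$ and $\Lambda\to\infty$, we have
$$h\to0,\qquad\Lambda^{-4}h^{-2}=N^{4-4\epsilon}\Lambda^{2+4s}\to0. \tag{8.3}$$
The second limit uses $s<-\frac12$. For $h\le1$ put
$$v(t,x,y)=\Lambda^2U(\Lambda^3t,\Lambda x,y/h),\qquad|y|\le\gamma/2,$$
and extend $v$ periodically in $y$. Then $v(t)\in\mathcal S$. Let $u(t)=\Phi_tv(0)$ and $t_*=\Lambda^{-3}t_N$.

*The data are small.* We have
$$\|v(0)\|_2+\Lambda N\|\partial_x^{-1}v(0)\|_2\lesssim(\Lambda N)^{3/2}h^{1/2}.$$
By interpolation,
$$\|u(0)\|_{\mathcal H^s}\lesssim(\Lambda N)^{3/2+s}h^{1/2}=N^{1/2+s+\epsilon}. \tag{8.4}$$

*The solution stays close to $v$.* The function $v$ solves KdV for each $y$. The $L^2$ energy estimate for $u-v$ and (8.2) give, on $[0,t_*]$,
$$\tfrac d{dt}\|u-v\|_2\le3\|v_x\|_\infty\|u-v\|_2+3\|\partial_x^{-1}v_{yy}\|_2\le C_N\Lambda^3\|u-v\|_2+C_N\Lambda^{1/2}h^{-3/2}.$$
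Hence $\|u(t_*)-v(t_*)\|_2\le C_N\Lambda^{-5/2}h^{-3/2}$.

*The solution is large.* Test against $F=\varphi(\Lambda x)\mathbf 1_{|y|\le h}$. We have
$$\|F\|_2\lesssim(h/\Lambda)^{1/2},\qquad\|F\|_{\mathcal H^{-s}}\lesssim\Lambda^{-s}(h/\Lambda)^{1/2}.$$
Lemma 8.1 with $A=N^{3/2}$ gives $|\langle v(t_*),F\rangle|\gtrsim\Lambda hN$. On the other hand,
$$|\langle u(t_*)-v(t_*),F\rangle|\le\Lambda h\cdot C_N\Lambda^{-4}h^{-2}.$$
By (8.3), we can choose $\Lambda=\Lambda(N)$ so large that $h\le1$ and this error is at most $\Lambda h$. Then for large $N$,
$$\|u(t_*)\|_{\mathcal H^s}\gtrsim\frac{\Lambda hN}{\Lambda^{-s}(h/\Lambda)^{1/2}}=N\Lambda^{3/2+s}h^{1/2}=N^\epsilon. \tag{8.5}$$

Let $N\to\infty$. Then $t_*\to0$, the right side of (8.4) tends to $0$, and the right side of (8.5) tends to infinity. This proves Theorem 1.2. ∎
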